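\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dir}{\overrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}

\title[Marked length spectrum rigidity in pinched curvature]{Shadowing, Steiner points and marked length spectrum rigidity in pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

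\begin{document}

\begin{abstract}
We prove that two closed $1/6$-pinched negatively curved manifolds of any dimension with the same marked length spectrum are isometric. In dimension at most $6$, it is enough that one metric be strictly $1/4$-pinched and the other negatively curved. For nonpositively curved Anosov metrics, without pinching, we extend the local rigidity and stability theorem of Guillarmou, Knieper and Lefeuvre to a $C^0$-neighborhood, with the $L^2$ norm in place of the $H^{-1/2}$ norm.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, manifolds are connected and of dimension $n\geq2$, and metrics are smooth unless stated otherwise. A metric on a closed manifold is called \emph{Anosov} if its geodesic flow is Anosov, as is the case in negative curvature. It is \emph{$\delta$-pinched} if its sectional curvature satisfies
\[
-a^2/\delta\leq K\leq -a^2
\]
for some constant $a>0$, and \emph{strictly $1/4$-pinched} if this holds for some $\delta>1/4$.

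\subsection{Global rigidity}

For a nontrivial free homotopy class $c$ of a closed manifold $(M,g)$, let $L_g(c)$ be the least length of a loop in $c$. The function $L_g$ is the \emph{marked length spectrum}. Two manifolds $(M_1,g_1)$ and $(M_2,g_2)$ have the same marked length spectrum if $L_{g_2}\circ f_*=L_{g_1}$ for a homotopy equivalence $f:M_1\to M_2$, which we call the marking.

The Burns--Katok conjecture \cite{BK85} predicts that, in negative curvature, $f$ is then homotopic to an isometry. It was proved for surfaces by Otal and Croke \cite{Ota90,Cro90}, a result extended to Anosov surfaces in \cite{GLP25}. In higher dimension it is known within a conformal class \cite{Kat88}, when one of the metrics is locally symmetric \cite{Ham99,BCG95}, and when the two metrics are close (see \S\ref{ss:local}). Beyond these cases, Biswas \cite{Bis15} showed that the universal covers are $(1,\log 2)$-quasi-isometric if $K\leq-1$, and Gogolev--Rodriguez Hertz \cite{GRH} that the geodesic flows of strictly $1/4$-pinched metrics are $C^1$-conjugate. The conjecture remains open for $n\geq3$, see for instance \cite{Hum26}. Our main result proves it under a pinching condition that does not depend on the dimension.

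\begin{theorem}\label{thm:global}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be closed negatively curved manifolds with the same marked length spectrum. Assume that either
\begin{enumerate}
\item[(i)] each of $g_1$ and $g_2$ is $1/6$-pinched, or
\item[(ii)] the curvatures of both metrics lie in one interval $[-11a^2,-a^2]$.
\end{enumerate}
Then the marking is homotopic to an isometry.
\end{theorem}

The metrics need not be close and the manifolds are not assumed to be diffeomorphic. The theorem covers all $1/4$-pinched metrics. In particular it applies to the Gromov--Thurston manifolds \cite{GT87}, which carry no metric of constant curvature. With a stronger assumption on $g_1$, no pinching is needed for $g_2$.

\begin{theorem}\label{thm:oneside}
Let $(M_1,g_1)$ be a closed $n$-dimensional manifold which is strictly $1/4$-pinched if $n\leq 6$, and $(\frac{n-1}{n+3})^2$-pinched if $n\geq7$. If $(M_2,g_2)$ is any closed negatively curved manifold with the same marked length spectrum, then the marking is homotopic to an isometry.
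\end{theorem}

To our knowledge, for $n\geq3$ the only metrics known to be determined among all negatively curved ones were the locally symmetric metrics.

\subsection{Local rigidity and stability}\label{ss:local}

Guillarmou and Lefeuvre \cite{GL19} proved the conjecture for metrics that are close in $C^k$, with $k$ large. Write $\mc{L}_+(g)$ and $\mc{L}_-(g)$ for the upper and lower limits of $L_g(c)/L_{g_0}(c)-1$ along primitive classes whose length tends to infinity. Our starting point is the following stability estimate.

\begin{theorem*}[Guillarmou--Knieper--Lefeuvre \cite{GKL22}]
Let $g_0$ be Anosov, and nonpositively curved if $n\geq3$. Let $k\geq3n/2+17$ and $\alpha\in(0,1)$. For each $g$ close enough to $g_0$ in $C^{k,\alpha}$ there is a diffeomorphism $\psi$ such that
\[
\|\psi^*g-g_0\|^2_{H^{-1/2}}\leq C\big(|\mc{L}_+(g)|+|\mc{L}_-(g)|\big).
\]
\end{theorem*}

Guedes Bonthonneau and Lefeuvre \cite{GBL} later obtained rigidity in a $C^{3+\eps}$-neighborhood, together with a linear estimate in terms of a H\"older norm of the geodesic stretch. Butt \cite{But25} proved bi-Lipschitz estimates when $g_0$ is locally symmetric. We show that closeness in $C^0$ suffices. Set $d_L(g,g_0):=\sup_c|\log (L_g(c)/L_{g_0}(c))|$.

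\begin{theorem}\label{thm:local}
Let $(M,g_0)$ be a closed Anosov manifold of nonpositive curvature. There exist $\eps,C>0$ such that, for every Anosov metric $g$ of class $C^2$ with $\|g-g_0\|_{C^0}\leq\eps$, there is a Lipschitz map $\phi:M\to M$ homotopic to the identity with
\[
\|\phi^*g_0-g\|^2_{L^2}\leq C\,d_L(g,g_0).
\]
If $L_g=L_{g_0}$, then $\phi$ is an isometry. If $g$ is divergence-free with respect to $g_0$, one can take $\phi=\Id$.
\end{theorem}

\begin{corollary}\label{cor:local}
Let $g_0$ be as in Theorem \ref{thm:local} and $\alpha\in(0,1)$. For each $g$ close enough to $g_0$ in $C^{2,\alpha}$ there is a $C^{3,\alpha}$-diffeomorphism $\psi$, isotopic to the identity, such that
\[
\|\psi^*g-g_0\|^2_{L^2}\leq C\big(|\mc{L}_+(g)|+|\mc{L}_-(g)|\big).
\]
\end{corollary}

We do not prove the full conjecture: pinching is needed in condition \eqref{eq:adm} below, and we do not know how to avoid it. Also, unlike \cite{GKL22,GBL}, our method does not apply when $g_0$ has some positive curvature.

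\subsection{Strategy}

Let $X,Y$ be the universal covers and $\Gamma$ the fundamental group. In \S\ref{sec:shadow} we attach to each $y\in Y$ a convex set $C_y\subset X$ of controlled size, so that every path in $Y$ is shadowed inside these sets by a path which is no longer. In \S\ref{sec:field} this lets us transfer $1$-Lipschitz functions from $X$ to $Y$. Averaging the transfers of ``linear'' functions gives a vector field $Z(x,y)\in T_xX$, a substitute for $-\exp_x^{-1}y$. In \S\ref{sec:global} we combine $Z$ with its analogue on $Y$ into a vector field on $(X\times Y)/\Gamma$ whose divergence along every $n$-plane is nonnegative, and positive unless the plane is the graph of a linear isometry. Testing it against a stationary varifold proves Theorem \ref{thm:global}. The other results come from the zero set of $Z$, studied in \S\ref{sec:zero}.

Several ideas come from earlier work. The function $r$ of \S\ref{ss:boundary} is due to Biswas \cite{Bis15}. The formula for $Z$ is modelled on the Steiner point of a convex body, and its combination with a ``work function'' is inspired by convex body chasing \cite{Sel20}. Averaging $1$-Lipschitz functions to obtain maps that do not increase energy or volume is the method of Besson--Courtois--Gallot \cite{BCG95} and Burago--Ivanov \cite{BI94,BI10,BI13}. Minimal graphs in a product were used by Schoen \cite{Sch93} for hyperbolic surfaces, and our duality argument is in the spirit of Sullivan \cite{Sul76}. In \S\ref{sec:zero} we use an inequality of Croke--Fathi \cite{CF90} and a second order expansion akin to that of \cite{CDS00}.

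\section{Preliminaries}

\noindent\textbf{Notation:} We write $dv$ for the rotation invariant probability measure on a unit sphere $S_xX$, and $|A|$ for the Hilbert--Schmidt norm. For $A$ symmetric,
\begin{equation}\label{eq:moments}
\int\la Av,v\ra\,dv=\frac{\Tr A}{n},\qquad \int\la Av,v\ra^2\,dv=\frac{2|A|^2+(\Tr A)^2}{n(n+2)}.
\end{equation}
In a Hadamard manifold, $\dir{xz}$ is the unit vector at $x$ pointing to $z$, and $D^t$ is the closed $t$-neighborhood of a set $D$. We will use Danskin's formula: a one-sided directional derivative of the maximum of a compact family of $C^1$ functions is the maximum of the derivatives of those functions that attain the maximum.

\subsection{Comparison geometry}

Let $X$ be a Hadamard manifold with $-b^2\leq K\leq-a^2\leq0$, and let $\mathbb{H}_a$ be the model space of curvature $-a^2$. Identify $T_xX$ isometrically with $T_o\mathbb{H}_a$. By Rauch's theorem,
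\[
\Theta_x:=\exp_o\circ\exp_x^{-1}:X\to\mathbb{H}_a
\]
is $1$-Lipschitz. The distance $d$ to a point satisfies $a\coth(ad)\leq\Hess d\leq b\coth(bd)$ on $(\nabla d)^\perp$. Formulas with $a=0$ are understood as limits.

When $a=1$ we set, for $\nu\in S_zX$,
\[
\beta_\nu(z'):=\log\big(\cosh d(z,z')-\sinh d(z,z')\,\la\nu,\dir{zz'}\ra\big).
\]
This is the Busemann function of $\mathbb{H}_1$ in the direction $\nu$, composed with $\Theta_z$.

\begin{lemma}\label{lem:beta}
Assume $K\leq-1$ and let $\nu,\nu'\in S_zX$.
\begin{enumerate}
\item[(i)] $\beta_\nu$ is $1$-Lipschitz, and $\beta_\nu+\beta_{\nu'}\geq\log\sin^2(\angle(\nu,\nu')/2)$.
\item[(ii)] If $\gamma$ is the geodesic with $\dot\gamma(0)=\nu$, then $\beta_{\dot\gamma(t)}\geq\beta_\nu+t$ for $t\geq0$.
\item[(iii)] If $B$ is a Busemann function of $X$ with $\nabla B(z)=-\nu$, then $B-B(z)\geq\beta_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
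Part (i) holds in $\mathbb{H}_1$, hence in $X$. For (ii), the function $h(t)=\cosh d(\gamma(t),z')$ satisfies $h''\geq h$, so $e^{-t}(h+h')=\exp(\beta_{\dot\gamma(t)}(z')-t)$ is nondecreasing. For (iii), let $t\to\infty$ in $d(\gamma(t),z')-t\geq d(\Theta_z\gamma(t),\Theta_zz')-t$.
\end{proof}

\subsection{The boundary at infinity}\label{ss:boundary}

Let $M_1=X/\Gamma$ and $M_2=Y/\Gamma$ be closed negatively curved manifolds with the same marked length spectrum, the groups being identified by the marking. They have the same dimension $n$. The equivariant homeomorphism $\partial X\simeq\partial Y$ preserves cross-ratios, see \cite[Theorem 2.2]{Ota92} and \cite[\S5]{Bis15}. By \cite[\S\S2--3]{Bis15}, there is therefore a unique function $u_\xi(x,y)$ on $\partial X\times X\times Y$ such that the Gromov products satisfy
\begin{equation}\label{eq:u}
u_\xi(x,y)+u_\eta(x,y)=2(\xi|\eta)_x-2(\xi|\eta)_y\qquad(\xi\neq\eta).
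\end{equation}
It is continuous and $\Gamma$-invariant, and $u_\xi(\cdot,y)$ and $-u_\xi(x,\cdot)$ are Busemann functions centered at $\xi$. Recall that $2(\xi|\eta)_x=(B_\xi+B_\eta)(x)-\min(B_\xi+B_\eta)$, where $B_\xi,B_\eta$ are Busemann functions. This quantity is nonnegative and vanishes exactly on the geodesic $(\xi,\eta)$. Set
\[
r(x,y):=\max_\xi u_\xi(x,y).
\]

\begin{lemma}\label{lem:r}
One has $\min_\xi u_\xi=-r$ and $d(x,z)\leq r(x,y)+r(z,y)$. If $u_\xi=r$ at $(x,y)$, there is $\eta$ such that $u_\eta=-r$ and $du_\eta=-du_\xi$ at $(x,y)$.
\end{lemma}

\begin{proof}
If $\xi$ is a minimizer and $\eta$ is opposite to $\xi$ as seen from $y$, then $u_\xi+u_\eta\geq0$ by \eqref{eq:u}. So $\min u\geq-r$. If $\xi$ is a maximizer and $\eta$ is opposite to $\xi$ as seen from $x$, then $u_\eta=-r-2(\xi|\eta)_y$. Hence $u_\eta=-r$, and $\xi,\eta$ are also opposite as seen from $y$, which gives $du_\eta=-du_\xi$. Finally, $d(x,z)=u_\xi(x,y)-u_\xi(z,y)$ when $\xi$ is the endpoint of the ray from $x$ through $z$.
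\end{proof}

Thus $r$ is unchanged when $X$ and $Y$ are exchanged, and it is proper on $(X\times Y)/\Gamma$.

\subsection{Maps that do not increase distances}

\begin{lemma}\label{lem:short}
Let $\phi$ be a $1$-Lipschitz homotopy equivalence from a closed Anosov manifold to a closed nonpositively curved manifold. If $\phi$ preserves the marked length spectrum, it is an isometry.
\end{lemma}

\begin{proof}
The image of a unit speed closed geodesic has speed at most $1$ and cannot be shorter than that geodesic, so it is a unit speed closed geodesic. Periodic orbits are dense, hence the lift of $\phi$ sends all unit speed geodesics to unit speed geodesics. The latter are minimizing, so the lift preserves distances. Being equivariant and onto, it descends to an isometry.
\end{proof}

\section{Shadowing}\label{sec:shadow}

In this section and the next, $X$ and $Y$ are the universal covers of two closed Riemannian $n$-manifolds with fundamental group $\Gamma$, and $X$ is nonpositively curved.

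\begin{definition}
A \emph{shadowing family} is a $\Gamma$-equivariant, locally bounded family $(C_y)_{y\in Y}$ of compact convex subsets of $X$ such that, for all $k\geq0$ and $y_0,\dots,y_k\in Y$, there are points $z_j\in C_{y_j}$ with $d(z_{j-1},z_j)\leq d(y_{j-1},y_j)$ for $1\leq j\leq k$.
\end{definition}

To check the last property, it suffices to find for each $y$ a nonempty collection $\mc{D}_y$ of nonempty compact sets such that
\begin{equation}\label{eq:scheme}
D\in\mc{D}_y\ \Longrightarrow\ D\cap C_y\in\mc{D}_y\ \text{ and }\ D^{d(y,y')}\in\mc{D}_{y'}\text{ for all }y'.
\end{equation}
Indeed, start from $D_0\in\mc{D}_{y_0}$ contained in $C_{y_0}$ and put $D_j=D_{j-1}^{d(y_{j-1},y_j)}\cap C_{y_j}$. These sets are nonempty, and one chooses $z_j\in D_j$ backwards from $j=k$.

\subsection{Equal marked length spectra}

\begin{proposition}\label{prop:shadow}
In the setting of \S\ref{ss:boundary}, assume that $X$ has curvature $K\leq-a^2<0$, and let $r_1>(\log2)/a$. Then $C_y:=\{r(\cdot,y)\leq r_1\}$ is a shadowing family.
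\end{proposition}

\begin{proof}
Rescale both metrics so that $a=1$.

\emph{Step 1: round sets.} For $z\neq z'$ in $X$ at distance $d$, let $U(z,z')$ be the set of $e\in S_zX$ with $\angle(e,\dir{zz'})<\arcsin\tanh(d/2)$. For $\nu\in S_zX$, the inequality $\beta_\nu(z')\leq0$ means $\la\nu,\dir{zz'}\ra\geq\tanh(d/2)$. Therefore
\begin{equation}\label{eq:cap}
\beta_\nu(z')\leq0\iff\la\nu,\cdot\ra\geq0\text{ on }U(z,z')\iff\la\nu,\cdot\ra>0\text{ on }U(z,z').
\end{equation}
Call a compact convex set $D$ \emph{round} if, for all distinct $z,z'\in D$ and all $e\in U(z,z')$, one has $\exp_z(te)\in D$ for all small $t>0$. By \eqref{eq:cap}:
\begin{itemize}
\item[$(*)$] if a $C^1$ function attains its minimum over a round set $D$ at a point where its gradient is a unit vector $\nu$, then $\beta_\nu\leq0$ on $D$.
\end{itemize}

Points are round, and so is the intersection of two round sets. The set $\{r(\cdot,y)\leq s\}$ is round as well. Indeed, if $z,z'$ belong to it and $u_\xi(z,y)=s$, then $u_\xi(\cdot,y)$ has negative derivative in every direction of $U(z,z')$, by Lemma \ref{lem:beta}(iii) and \eqref{eq:cap}. Danskin's formula then gives the claim.

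Finally, if $D$ is round and $t>0$, then $D^t$ is round. It is convex, and we only need to consider points $z$ with $d(z,D)=t$. Let $\gamma:[0,t]\to X$ be the geodesic from $z$ to its nearest point in $D$. Applying $(*)$ to $d(z,\cdot)$ gives $\beta_{\dot\gamma(t)}\leq0$ on $D$. By Lemma \ref{lem:beta}, $\beta_{\dot\gamma(0)}\leq-t$ on $D$, and so $\beta_{\dot\gamma(0)}\leq0$ on $D^t$. Hence, for $z'\in D^t$, every $e\in U(z,z')$ makes an acute angle with $\dot\gamma(0)$. It thus points into the ball $B(\gamma(t),t)\subset D^t$.

\emph{Step 2: the collections $\mc{D}_y$.} Let $\mc{D}_y$ consist of the nonempty round sets $D$ with
\[
\chi_y(D):=\max_\xi\min_{z\in D}u_\xi(z,y)\leq0.
\]
Busemann functions have unit gradient and their gradient lines are geodesics, so $\chi_y(D^t)=\chi_y(D)-t$. Moreover $\chi_y(D)$ is $1$-Lipschitz in $y$. Hence $\mc{D}_y$ contains large balls, and the second conclusion of \eqref{eq:scheme} holds.

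\emph{Step 3: truncation.} Fix $y$, drop it from the notation, and let $D\in\mc{D}_y$. For $s\geq s_0:=\min_Dr$, consider the round set $D_s=D\cap\{r\leq s\}$ and put $\chi(s)=\chi(D_s)$. Since $D$ and $r$ are convex, $D_s$ is continuous in $s$ for the Hausdorff distance. So $\chi(s)$ is continuous, and it is nonpositive for large $s$. We claim that
\begin{equation}\label{eq:gap}
\chi(s)>0\ \Longrightarrow\ 2\cosh\chi(s)\geq e^s.
\end{equation}
Choose $\xi$ and $z\in D_s$ with $\chi(s)=u_\xi(z)=\min_{D_s}u_\xi$. Then $r(z)=s$: otherwise $z$ would be a local, hence global, minimum of $u_\xi$ on $D$, contradicting $\chi(D)\leq0$. Pick $\zeta$ with $u_\zeta(z)=s$, and let $\theta$ be the angle between $\nabla u_\xi(z)$ and $\nabla u_\zeta(z)$. By $(*)$, $\beta_{\nabla u_\xi(z)}\leq0$ on $D_s$. Lemma \ref{lem:beta}(i),(iii) then gives, on $D_s$,
\[
u_\zeta\geq s+\beta_{-\nabla u_\zeta(z)}\geq s+\log\cos^2(\theta/2).
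\]
Thus $e^s\cos^2(\theta/2)\leq e^{\chi(s)}$. If $\theta\neq0$, the same lemma and \eqref{eq:u} give
\[
\chi(s)+s=u_\xi(z)+u_\zeta(z)\leq2(\xi|\zeta)_z\leq-\log\sin^2(\theta/2).
\]
So in all cases $e^s\sin^2(\theta/2)\leq e^{-\chi(s)}$. Adding the two bounds proves \eqref{eq:gap}.

Let $s_1=\max(s_0,r_1)$. Since $e^{r_1}>2$, \eqref{eq:gap} shows that $\chi$ omits an interval $(0,\delta)$ on $[s_1,\infty)$. By continuity $\chi(s_1)\leq0$. A Busemann function of $X$ is not constant on any segment, so $r$ at the midpoint of a segment is less than its larger value at the endpoints. Hence $D_{s_0}$ is a point and $\chi(s_0)=s_0$. This excludes $s_0\geq r_1$. Therefore $D\cap C_y=D_{r_1}\in\mc{D}_y$.
\end{proof}

\subsection{Nearby metrics}

\begin{proposition}\label{prop:shadowloc}
Let $(M,g_0)$ be a closed Anosov manifold of nonpositive curvature and let $\sigma>0$. There is $\eps>0$ with the following property. If $g\leq(1+\eps)^2g_0$ and $L_g\geq L_{g_0}$, then the closed $g_0$-balls $C_y=\overline B(y,\sigma)$ form a shadowing family for $X=(\widetilde M,g_0)$ and $Y=(\widetilde M,g)$.
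\end{proposition}

\begin{proof}
Write $d_0$ and $d_g$ for the two distances on $\widetilde M$. First, there is $\eta\in(0,\sigma/2]$ such that, for every $w$ and every $g_0$-segment $[p,p']$ of length $\sigma/2$ with midpoint $p''$,
\begin{equation}\label{eq:uc}
d_0(w,p'')\leq\max\big(d_0(w,p),d_0(w,p')\big)-\eta.
\end{equation}
Otherwise, by cocompactness and convexity, a distance function or a Busemann function would be constant on a segment. The first case is impossible. In the second, there would be a nonzero stable Jacobi field $J$ with $|J|'(0)=0$. As $|J|$ is convex, it could not tend to $0$, contrary to the Anosov property.

Next, we claim that $d_0\leq d_g+\eta$ if $\eps$ is small. Let $\delta>0$ be small. By the specification property \cite{Bow72}, there is $t_0$ such that, for all $p,p'$ with $t=d_0(p,p')$, some lift $\gamma$ of a closed $g_0$-geodesic has $\gamma(0)$ and $\gamma(t)$ within $\delta$ of $p$ and $p'$, and has a period $L\in[t,t+t_0]$. Since $L_g\geq L_{g_0}$,
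\[
L\leq d_g(\gamma(0),\gamma(L))\leq d_g(p,p')+(1+\eps)(2\delta+L-t).
\]
Thus $t\leq d_g(p,p')+2\delta(1+\eps)+\eps t_0$. The claim follows by choosing $\delta$ and then $\eps$.

Now set $\varrho_w(y)=\eta+\inf_p(d_0(w,p)+d_g(p,y))$. This function is $1$-Lipschitz on $Y$, and $d_0(w,y)\leq\varrho_w(y)\leq d_0(w,y)+\eta$. Let $\mc{D}_y$ consist of the nonempty compact convex sets $D\subset X$ with $d_0(w,D)\leq\varrho_w(y)$ for all $w$. It contains $\{y\}$, and the second conclusion of \eqref{eq:scheme} is clear.

For the first one, let $D\in\mc{D}_y$. Taking $w=y$ gives $p\in D$ with $d_0(p,y)\leq\eta$. Given any $w$, choose $z\in D$ with $d_0(w,z)\leq\varrho_w(y)$. If $d_0(p,z)\leq\sigma/2$, then $z\in C_y$. If not, let $[p,p']\subset[p,z]$ have length $\sigma/2$. By convexity $d_0(w,\cdot)\leq\varrho_w(y)+\eta$ on $[p,z]$. So by \eqref{eq:uc} the midpoint $p''\in D\cap C_y$ satisfies $d_0(w,p'')\leq\varrho_w(y)$.
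\end{proof}

\section{A vector field on the product}\label{sec:field}

Assume that $X$ has curvature $-b^2\leq K\leq-a^2\leq0$, and fix a shadowing family $(C_y)$.

\subsection{Test functions}

For $v\in S_xX$ and $z\in X$, with $d=d(x,z)$, define $\ell_v(z)$ by
\[
\sinh(a\ell_v(z))=-\sinh(ad)\la v,\dir{xz}\ra=a^{-1}\la v,\nabla_x\cosh(ad)\ra,
\]
and by $\ell_v(z)=-\la v,\exp_x^{-1}z\ra$ if $a=0$. This is smooth in $(v,z)$. It is $1$-Lipschitz in $z$, because it is the signed distance from $\Theta_x(z)$ to a hyperplane of $\mathbb{H}_a$. Let $m(v,z)\in T_xX$ be its gradient in $x$, with $v$ moved by parallel transport.

For $R>0$ put $\Lambda(R):=\frac{b\tanh(aR)}{a\tanh(bR)}$. This is nondecreasing in $R$, and $1\leq\Lambda\leq b/a$. We say that $\kappa>0$ is \emph{admissible for $R$} if
\begin{equation}\label{eq:adm}
\rho\,(\Lambda(R)-1)\leq2\kappa+\sqrt{8\kappa(\rho-1)}\qquad\text{for }1\leq\rho\leq\cosh(aR).
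\end{equation}
By concavity, this inequality holds on an interval as soon as it holds at both ends. For $e\in T_xX$ with $\la e,v\ra>0$, write $e^\perp=e-\la e,v\ra v$ and
\[
\Psi_v(e):=\la e,v\ra-\frac{\kappa}{2}\,\frac{|e^\perp|^2}{\la e,v\ra}.
\]
We also set $\Psi_v(0):=0$.

\begin{lemma}\label{lem:m}
If $\kappa$ is admissible for $R$ and $d(x,z)\leq R$, then $\la m(v,z),e\ra\geq\Psi_v(e)$.
\end{lemma}

\begin{proof}
Differentiating the definition of $\ell_v$ gives $m=\rho Hv$, where
\[
\rho=\frac{\cosh(ad)}{\cosh(a\ell_v(z))}\in[1,\cosh(aR)],\qquad H=\frac{\Hess_x\cosh(ad)}{a^2\cosh(ad)}.
\]
By Hessian comparison, $1\leq H\leq\Lambda:=\Lambda(R)$. So $S=\rho H-\Id$ has spectrum in $[\alpha_-^2,\alpha_+^2]$, with $\alpha_-=\sqrt{\rho-1}$ and $\alpha_+=\sqrt{\rho\Lambda-1}$. Condition \eqref{eq:adm} says that $(\alpha_+-\alpha_-)^2\leq2\kappa$. Let $s=\la Sv,v\ra\geq0$. From $(S-\alpha_-^2)(\alpha_+^2-S)\geq0$ we get
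\[
|(Sv)^\perp|^2\leq(\alpha_-^2+\alpha_+^2)s-\alpha_-^2\alpha_+^2-s^2\leq(\alpha_+-\alpha_-)^2s\leq2\kappa s.
\]
Hence $\la m,e\ra\geq(1+s)\la e,v\ra-\sqrt{2\kappa s}\,|e^\perp|\geq\Psi_v(e)$.
\end{proof}

\subsection{Transfer and averaging}

For a $1$-Lipschitz function $\ell$ on $X$, define
\[
T\ell(y):=\sup_{\substack{k\geq0\\ y=y_0,y_1,\dots,y_k}}\ \min_{z_j\in C_{y_j}}\Big(\ell(z_0)+\sum_{j=1}^k\big(d(z_{j-1},z_j)-d(y_{j-1},y_j)\big)\Big).
\]
By the shadowing property $T\ell(y)\leq\max_{C_y}\ell$, so $T\ell$ is finite. Adding a point $y'$ at the start of a sequence, and using $\ell(z')+d(z',z_0)\geq\ell(z_0)$, gives $T\ell(y')\geq T\ell(y)-d(y,y')$. Together with the definition, this shows that for any two $1$-Lipschitz functions
\begin{equation}\label{eq:T}
T\ell'(y')-T\ell(y)\geq\min_{C_y}(\ell'-\ell)-d(y,y').
\end{equation}
Consequently $(v,y)\mapsto T\ell_v(y)$ is locally Lipschitz, and so is the $\Gamma$-equivariant field
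\[
Z(x,y):=n\int_{S_xX}T\ell_v(y)\,v\,dv\ \in T_xX.
\]

\begin{proposition}\label{prop:Z}
Let $\kappa$ be admissible for $R$.
\begin{enumerate}
\item[(i)] If $\nu\in S_xX$ and $\la\nu,\exp_x^{-1}z\ra<0$ for all $z\in C_y$, then $\la Z(x,y),\nu\ra>0$.
\item[(ii)] Let $\Phi=(\Phi_1,\Phi_2):\Sigma\to X\times Y$ be a locally Lipschitz map on a manifold, such that $C_y\subset\overline B(x,R)$ for all $(x,y)$ in its image. At almost every $p\in\Sigma$ there is a bounded measurable family of linear forms $\omega_v$ on $T_p\Sigma$, indexed by $v\in S_{\Phi_1(p)}X$, such that
\[
\nabla_e(Z\circ\Phi)=n\int\omega_v(e)\,v\,dv,\qquad\omega_v(e)\geq\Psi_v(d\Phi_1(e))-|d\Phi_2(e)|.
\]
The inequality holds for almost every $v$ and all $e$ for which its right-hand side is defined.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\la v,\nu\ra>0$ and $v^*=v-2\la v,\nu\ra\nu$. Then $\ell_v>\ell_{v^*}$ on $C_y$, so $T\ell_v(y)>T\ell_{v^*}(y)$ by \eqref{eq:T}. Now pair $v$ with $v^*$ in the integral.

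(ii) In a local orthonormal frame of $TX$, the function $F(p,v)=T\ell_v(\Phi_2(p))$, where $v$ is based at $\Phi_1(p)$, is locally Lipschitz on $\Sigma\times\mathbb{S}^{n-1}$. By the theorems of Rademacher and Fubini, for almost every $p$ the map $\Phi$ is differentiable at $p$ and $F$ is differentiable at $(p,v)$ for almost every $v$. This property does not depend on the frame, which we may therefore take parallel at $\Phi_1(p)$. Put $\omega_v=\partial_pF(p,v)$. The formula follows by dominated convergence. By \eqref{eq:T},
\[
\omega_v(e)\geq\min_{z\in C_{\Phi_2(p)}}\la m(v,z),d\Phi_1(e)\ra-|d\Phi_2(e)|,
\]
and we conclude with Lemma \ref{lem:m}.
\end{proof}

\section{The proof of Theorem \ref{thm:global}}\label{sec:global}

We use the notation of \S\ref{ss:boundary} and give $N=(X\times Y)/\Gamma$ the product metric. If $\Pi$ is a tangent $n$-plane with orthonormal basis $(e_i)$ and $W$ is a vector field, we write $\Div_\Pi W=\sum_i\la\nabla_{e_i}W,e_i\ra$.

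\subsection{Choice of constants}

Let $g_i$ have curvature in $[-b_i^2,-a_i^2]$, where $b_i=\sqrt6\,a_i$ in case (i), and $a_1=a_2$, $b_i=\sqrt{11}\,a_i$ in case (ii). Put $a=\min(a_1,a_2)$ and, for $\eps>0$,
\[
r_i=\frac{\log2}{a_i}+\eps,\qquad r_*=\frac{\log 2}{a}+2\eps,\qquad R_i=r_i+r_*+\eps.
\]

\begin{lemma}
For $\eps$ small, there is $\kappa<1$ which is admissible for $R_1$ in $X$ and for $R_2$ in $Y$.
\end{lemma}

\begin{proof}
By continuity, it suffices to check that \eqref{eq:adm} is strict for $\kappa=1$ and $\eps=0$.

In case (i), the topological entropy of $g_i$ lies in $[(n-1)a_i,(n-1)b_i]$ and is determined by the lengths of closed geodesics. So $a_i/a\leq\sqrt6<2.45$. Hence $\cosh(a_iR_i)\leq\cosh(3.45\log2)<5.52$, while $\Lambda-1<1.45$. The inequality is strict at $\rho=1$. It is also strict at $\rho=5.52$, since $5.52\times1.45=8.004<2+\sqrt{36.16}$.

In case (ii), $aR_i=\log4$. Thus $\cosh(aR_i)=17/8<3$ and $\Lambda=\frac{15}{17}\sqrt{11}\coth(\sqrt{11}\log4)<3$. The inequality is strict at $\rho=1$ and at $\rho=3$.
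\end{proof}

Fix such $\eps$ and $\kappa$. Let $Z(x,y)\in T_xX$ be the field associated with the shadowing family $\{r(\cdot,y)\leq r_1\}$ of Proposition \ref{prop:shadow}. Exchanging $X$ and $Y$, let $Z'(x,y)\in T_yY$ be the field associated with $\{r(x,\cdot)\leq r_2\}$. Then $V=(Z,Z')$ is a locally Lipschitz vector field on $N$.

\subsection{Divergence along $n$-planes}

\begin{lemma}\label{lem:div}
There is a continuous function $E\geq0$ on the bundle of tangent $n$-planes of $N$, vanishing only on graphs of linear isometries $T_xX\to T_yY$, such that at almost every point of $\{r<r_*+\eps\}$ one has $\Div_\Pi V\geq E(\Pi)$ for all $\Pi$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:r}, Proposition \ref{prop:Z}(ii) applies to the inclusion of $\{r<r_*+\eps\}$, both for $Z$ and for $Z'$. Let $P$ be the orthogonal projection onto $\Pi$. Then
\[
\Div_\Pi(Z,0)=n\int_{S_xX}\omega_v(P(v,0))\,dv.
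\]
Write $P(v,0)=(e_v,e'_v)$ and $s_v=\la e_v,v\ra$. As $P$ is an orthogonal projection, $|e_v|^2+|e_v'|^2=s_v$, that is
\begin{equation}\label{eq:proj}
|e_v^\perp|^2+|e'_v|^2=s_v(1-s_v).
\end{equation}
In particular $|e_v'|\leq1/2$, and if $s_v>0$,
\[
\frac{|e_v^\perp|^2}{2s_v}=\frac12-\frac{s_v^2+|e'_v|^2}{2s_v}\leq\frac12-|e'_v|.
\]
Therefore
\[
\omega_v(P(v,0))\geq\Psi_v(e_v)-|e_v'|\geq s_v-\tfrac12+(1-\kappa)\big(\tfrac12-|e'_v|\big).
\]
This also holds if $s_v=0$, since then $P(v,0)=0$. Let $P_X$ and $P_Y$ be the diagonal blocks of $P$. Integrating in $v$ gives
\[
\Div_\Pi(Z,0)\geq\Tr P_X-\frac n2+E(\Pi),\qquad E(\Pi):=n(1-\kappa)\int\big(\tfrac12-|e'_v|\big)\,dv\geq0.
\]
In the same way $\Div_\Pi(0,Z')\geq\Tr P_Y-n/2$. Since $\Tr P_X+\Tr P_Y=n$, the inequality follows.

If $E(\Pi)=0$, then $|e_v'|=1/2$ for all $v$, and \eqref{eq:proj} forces $e_v=v/2$. So $\Pi$ is the graph of the linear isometry $v\mapsto2e'_v$.
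\end{proof}

\subsection{A stationary varifold}

Let $\mc{G}$ be the compact space of tangent $n$-planes of $N$ based at points of $\Omega=\{r\leq r_*\}$.

\begin{lemma}\label{lem:var}
There is a probability measure $\mu$ on $\mc{G}$, carried by graphs of linear isometries, such that $\int\Div_\Pi W\,d\mu(\Pi)=0$ for every smooth vector field $W$ on $N$.
\end{lemma}

\begin{proof}
The graph of a smooth equivariant map $X\to Y$ defines a section $\iota:M_1\to N$ of the projection $N\to M_1$. Choose $r^*>r_*$ with $r\leq r^*$ on its image. Call a continuous vector field $W$ \emph{outgoing} if $du_\xi(W)>0$ at all $(x,y,\xi)$ with $u_\xi(x,y)=r(x,y)\in[r_*,r^*]$. These triples form a compact set modulo $\Gamma$, so outgoing fields form a convex cone which is open for locally uniform convergence.

The field $V$ is outgoing. Indeed, for such a triple and $z\in C_y$ we have $u_\xi(z,y)\leq r_1<u_\xi(x,y)$. By convexity $\la\nabla_xu_\xi,\exp_x^{-1}z\ra<0$, and Proposition \ref{prop:Z}(i) gives $du_\xi(Z,0)>0$. The same argument on $Y$, applied to $-u_\eta$ with $\eta$ as in Lemma \ref{lem:r}, gives $du_\xi(0,Z')>0$.

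Let $W$ be smooth and outgoing. We claim that $\Div_\Pi W$ cannot be positive on all of $\mc{G}$. By Danskin's formula, $r$ decreases at a uniform rate along the flow $\varphi_t$ of $-W$ while $r\in[r_*,r^*]$. So $\varphi_t\circ\iota$ is defined for all $t\geq0$, and takes values in $\Omega$ for large $t$. If $\Div_\Pi W>0$ on $\mc{G}$, the first variation formula shows that the volume of $\varphi_t\circ\iota$ tends to $0$. But its projection to $M_1$ is homotopic to the identity, hence onto, so this volume is at least $\vol(M_1)$. This proves the claim.

Thus the convex cone of functions $\Pi\mapsto\Div_\Pi W$, with $W$ smooth and outgoing, does not meet the open cone of positive functions in $C^0(\mc{G})$. The Hahn--Banach theorem provides a probability measure $\mu$ on $\mc{G}$ such that $\int\Div_\Pi W\,d\mu\leq0$ for all these $W$.

Mollify $V$ in charts and patch with a partition of unity, to obtain smooth fields $V_j\to V$ locally uniformly. Up to an error tending uniformly to $0$ on $\Omega$, the value of $\nabla V_j$ at a point is an average of nearby values of $\nabla V$. Since $\nabla V$ is locally bounded and $E$ is continuous, Lemma \ref{lem:div} gives $\Div_\Pi V_j\geq E(\Pi)-o(1)$ uniformly on $\mc{G}$. Now let $W$ be any smooth field. For $|s|$ small, $V_j+sW$ is outgoing for all large $j$. Hence
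\[
\int E\,d\mu+s\int\Div_\Pi W\,d\mu\leq0.
\]
As $E\geq0$ and $s$ may have either sign, both integrals vanish.
\end{proof}

\subsection{End of the proof}

Lift $\mu$ to a $\Gamma$-invariant Radon measure $\tilde\mu$ on the set of triples $(x,y,O)$, where $r(x,y)\leq r_*$ and $O:T_xX\to T_yY$ is a linear isometry. This set projects properly to $X$. By summing over $\Gamma$, the identity of Lemma \ref{lem:var} holds for $\tilde\mu$ and every smooth field on $X\times Y$ whose support meets $\{r\leq r_*\}$ in a compact set. Apply it to $(h(y)W(x),0)$, where $h\in C^\infty(Y)$ and $W$ is a compactly supported field on $X$. We get
\begin{equation}\label{eq:stat}
\int\big(h(y)\Div W(x)+dh_y(OW(x))\big)\,d\tilde\mu=0.
\end{equation}

With $h=1$, this shows that the projection of $\tilde\mu$ to $X$ is a constant multiple of the volume. Disintegrate $\tilde\mu$ over $X$, and let $\mu_x$ be the projections to $Y$ of the conditional measures. They are compactly supported probability measures and depend equivariantly on $x$. By \eqref{eq:stat}, the distributional gradient of $x\mapsto\int h\,d\mu_x$ is bounded by $\sup|dh|$. Use this for a countable set of smooth $1$-Lipschitz functions which is dense, for locally uniform convergence, among all $1$-Lipschitz functions. We find that the $1$-Wasserstein distance between $\mu_x$ and $\mu_{x'}$ is at most $d(x,x')$, for all $x,x'$ in an invariant set of full measure.

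In a Hadamard manifold, the barycenter is $1$-Lipschitz for the $1$-Wasserstein distance \cite[Theorem 6.3]{Stu03}. So the map sending $x$ to the barycenter of $\mu_x$ extends to an equivariant $1$-Lipschitz map $X\to Y$. The induced map $M_1\to M_2$ is homotopic to the marking, and it is an isometry by Lemma \ref{lem:short}.\qed

\section{The zero set of the vector field}\label{sec:zero}

\subsection{A Lipschitz map}

We return to the setting of \S\ref{sec:field}, where nothing is assumed on the curvature of $Y$.

\begin{proposition}\label{prop:zero}
Let $\mc{U}\subset X\times Y$ be an open set whose slices $\mc{U}_y\subset X$ are convex, contain $C_y$ and have diameter at most $R$. Assume that some $\kappa<2/(n-1)$ is admissible for $R$. Then there is an equivariant Lipschitz map $\phi:Y\to X$ with the following property at almost every $y$. If $Q:T_{\phi(y)}X\to T_yY$ is linear and $G=d\phi\circ Q$ is symmetric with eigenvalues $\lambda_i\geq0$, then
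\begin{equation}\label{eq:key}
\frac1n\sum_i\lambda_i-\frac{\kappa}{2n}\sum_{i<j}\big(\sqrt{\lambda_i}-\sqrt{\lambda_j}\big)^2\leq\int|Qv|\,dv.
\end{equation}
\end{proposition}

\begin{proof}
Fix $y$ and apply Proposition \ref{prop:Z}(ii) to $x\mapsto(x,y)$. Almost everywhere in $\mc{U}_y$, for every unit vector $e$,
\[
\la\nabla_eZ,e\ra=n\int\omega_v(\la e,v\ra e)\,dv\geq n\int\Big(\la e,v\ra^2-\frac\kappa2\big(1-\la e,v\ra^2\big)\Big)dv=1-\frac{\kappa(n-1)}2=:c_0>0.
\]
So $\la Z(\gamma,y),\dot\gamma\ra$ increases at rate at least $c_0$ along almost every unit speed geodesic $\gamma$ in $\mc{U}_y$, and by continuity along all of them. By Proposition \ref{prop:Z}(i), $Z(\cdot,y)$ has no zero outside the convex set $C_y$ and points outwards on large spheres. It therefore has exactly one zero $\phi(y)$. For $y'$ near $y$, both $\phi(y)$ and $\phi(y')$ lie in $\mc{U}_{y'}$, so
\[
c_0\,d(\phi(y),\phi(y'))\leq|Z(\phi(y),y')|\leq n\,d(y,y').
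\]
Thus $\phi$ is Lipschitz. It is equivariant by uniqueness.

Now apply Proposition \ref{prop:Z}(ii) to $\Phi=(\phi,\Id)$. Since $Z\circ\Phi=0$, we have $\int\omega_v(Qv)\,dv=0$, and so $\int\Psi_v(Gv)\,dv\leq\int|Qv|\,dv$. In an orthonormal eigenbasis of $G$,
\[
\frac{|(Gv)^\perp|^2}{\la Gv,v\ra}=\sum_{i<j}\frac{(\lambda_i-\lambda_j)^2v_i^2v_j^2}{\la Gv,v\ra}\leq\sum_{i<j,\ \lambda_i\neq\lambda_j}\frac{(\lambda_i-\lambda_j)^2v_i^2v_j^2}{\lambda_iv_i^2+\lambda_jv_j^2}.
\]
Use polar coordinates in the $(v_i,v_j)$-plane. The mean of $v_i^2+v_j^2$ is $2/n$, and
\[
\frac1{2\pi}\int_0^{2\pi}\frac{\cos^2\theta\sin^2\theta}{\lambda_i\cos^2\theta+\lambda_j\sin^2\theta}\,d\theta=\frac{1}{2(\sqrt{\lambda_i}+\sqrt{\lambda_j})^2}.
\]
So the term of index $(i,j)$ has mean $(\sqrt{\lambda_i}-\sqrt{\lambda_j})^2/n$, which proves \eqref{eq:key}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:oneside}}

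In both cases $g_1$ is strictly $1/4$-pinched, so its Anosov splitting is $C^1$ \cite{HP75}. Hamenst\"adt \cite[Theorem A]{Ham99} proved that two closed negatively curved manifolds with the same marked length spectrum have the same volume if one of them has a $C^1$ Anosov splitting. Thus $\vol(M_1)=\vol(M_2)$.

Rescale both metrics so that $g_1$ has curvature in $[-b^2,-1]$, with $b=2$ if $n\leq6$ and $b=\frac{n+3}{n-1}$ if $n\geq7$. Take
\[
C_y=\{r(\cdot,y)\leq\log2+\eps\},\qquad\mc{U}=\{r<\log2+2\eps\},\qquad R=\log4+4\eps,\qquad2\kappa=\Lambda(R)-1.
\]
Condition \eqref{eq:adm} reduces to $(\cosh R-1)(\Lambda(R)-1)\leq4$, which holds for small $\eps$. We also have $\kappa<2/(n-1)$ for small $\eps$. For $n\geq7$ this follows from $\Lambda<b$, and for $n\leq6$ from $\Lambda(\log4)=514/289<9/5$. So Propositions \ref{prop:shadow} and \ref{prop:zero} give a Lipschitz homotopy inverse $\phi:M_2\to M_1$ of the marking.

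Let $s_i$ be the singular values of $d\phi$. By polar decomposition, we can apply \eqref{eq:key} with $Q$ an isometry and $\lambda_i=s_i$. Its right-hand side is then $1$. On the other hand, the inequality of arithmetic and geometric means gives
\[
|\det d\phi|^{1/n}\leq\frac{2}{n(n-1)}\sum_{i<j}\sqrt{s_is_j}=\frac1n\sum_is_i-\frac1{n(n-1)}\sum_{i<j}\big(\sqrt{s_i}-\sqrt{s_j}\big)^2.
\]
As $\kappa<2/(n-1)$, we obtain $|\det d\phi|\leq1$, with equality only if all $s_i$ equal $1$. Since $\phi$ is onto and the volumes agree, the area formula forces equality almost everywhere. So $\phi$ is $1$-Lipschitz, and it is an isometry by Lemma \ref{lem:short}.\qed

\subsection{The proof of Theorem \ref{thm:local}}

Write $d_L=d_L(g,g_0)$, so that $d_L=O(\eps)$, and set $g'=e^{2d_L}g$. Then $L_{g_0}\leq L_{g'}\leq e^{2d_L}L_{g_0}$ and $\|g'-g\|_{C^0}\leq Cd_L$. It therefore suffices to prove the estimates for $g'$. Put
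\[
c_n=\frac1{4n^2(n+2)},\qquad\kappa=2c_n,\qquad a=0.
\]
Here $\Lambda(R)=bR\coth(bR)$, so $\kappa$ is admissible for $R=4\sigma$ if $\sigma$ is small. For $\eps$ small, Proposition \ref{prop:shadowloc} applies to $g'$. Proposition \ref{prop:zero}, with $\mc{U}=\{d_0(x,y)<2\sigma\}$, then gives a Lipschitz map $\phi:(M,g')\to(M,g_0)$ homotopic to the identity.

For a linear map $A$ between Euclidean $n$-spaces, let $I(A)=\int|Av|\,dv$. This depends only on the singular values of $A$. Every Lipschitz map $\psi:(M,g')\to(M,g_0)$ homotopic to the identity satisfies the Croke--Fathi type inequality
\begin{equation}\label{eq:CF}
\int_M\big(1-I(d\psi)\big)\,d\!\vol_{g'}\leq2d_L\vol_{g'}(M).
\end{equation}
Indeed, if $\psi$ is smooth, the mean of $|d\psi(v)|$ along any closed $g'$-geodesic is at least $e^{-2d_L}$, and the Liouville measure of $g'$ is a weak limit of periodic measures \cite{Sig72}. The Lipschitz case follows by approximation.

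\emph{The general estimate.} Apply \eqref{eq:key} with $Q$ the adjoint of $d\phi$. Then $\lambda_i=s_i^2$, where the $s_i$ are the singular values of $d\phi$, and the right-hand side is $I(d\phi)$. If $d\phi\neq0$, write $G=s^2(\Id+G_0)$ with $s>0$ and $\Tr G_0=0$, and let $\tau=|G_0|^2\leq n^2$. We have
\[
\frac1n\sum_{i<j}(s_i-s_j)^2\leq\sum_i(s_i-s)^2\leq s^2\tau.
\]
Moreover $\sqrt{1+t}\leq1+\frac t2-\frac{t^2}{8n}$ for $t=\la G_0v,v\ra\in[-1,n-1]$. With \eqref{eq:key} and \eqref{eq:moments}, these two facts give
\[
s^2(1-c_n\tau)\leq I(d\phi)\leq s(1-c_n\tau).
\]
Hence $s\leq1$, and
\[
1-I(d\phi)\geq1-s+c_ns\tau\geq c_n\big(n(1-s^2)^2+s^4\tau\big)=c_n|\phi^*g_0-g'|_{g'}^2.
\]
The resulting inequality also holds where $d\phi=0$. Integrating and using \eqref{eq:CF} proves the estimate. If $d_L=0$, then $\phi$ is $1$-Lipschitz, and it is an isometry by Lemma \ref{lem:short}.

\emph{The divergence-free case.} Now $h=g'-g_0$ is divergence-free and $\|h\|_{C^0}=O(\eps)$. View $h$ as a $g_0$-symmetric endomorphism, and write $h_v=\la hv,v\ra$ and $Q=\Id-h$. Let $\iint$ denote integration over the unit tangent bundle of $g_0$ against $dv\,d\!\vol_{g_0}$. Take $\Phi(y)=(y,y)$ in Proposition \ref{prop:Z}(ii). Then $Z\circ\Phi$ is a Lipschitz vector field on $M$. Since $Q$ is divergence-free, integration by parts gives $\iint\omega_v(Qv)=0$. Thus
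\[
\iint|Qv|_{g'}\geq\iint\Psi_v(Qv)\geq\iint\big(1-h_v-\kappa|hv|^2\big).
\]
As $|Qv|_{g'}=1-\frac12h_v-\frac12|hv|^2-\frac18h_v^2+O(|h|^3)$, this reads
\begin{equation}\label{eq:one}
\iint\Big(-\frac12h_v+\frac12|hv|^2+\frac18h_v^2-\kappa|hv|^2\Big)\leq C\eps\|h\|_{L^2}^2.
\end{equation}
Next use \eqref{eq:CF} with $\psi=\Id$. Here $I(d\psi)=\int\la(\Id+h)^{-1}v,v\ra^{1/2}dv$ and $d\!\vol_{g'}=\det(\Id+h)^{1/2}d\!\vol_{g_0}$. Expanding to second order gives
\begin{equation}\label{eq:two}
\iint\Big(\frac12h_v-\frac12|hv|^2+\frac18h_v^2+\frac{(\Tr h)^2}{4n}\Big)\leq Cd_L+C\eps\|h\|_{L^2}^2.
\end{equation}
Adding \eqref{eq:one} and \eqref{eq:two} and using \eqref{eq:moments}, we find
\[
\Big(\frac1{2n(n+2)}-\frac\kappa n-C\eps\Big)\|h\|^2_{L^2}\leq Cd_L.
\]
The constant on the left is positive for small $\eps$, which completes the proof.\qed

\begin{proof}[Proof of Corollary \ref{cor:local}]
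A metric $g$ close to $g_0$ in $C^{2,\alpha}$ is Anosov. By the slice lemma \cite[Lemma 2.4]{GKL22}, there is a $C^{3,\alpha}$-diffeomorphism $\psi$, close to the identity, such that $\psi^*g$ is divergence-free with respect to $g_0$. Theorem \ref{thm:local} gives $\|\psi^*g-g_0\|_{L^2}^2\leq Cd_L(g,g_0)$.

The ratio $L_g(c)/L_{g_0}(c)$ is the mean, over the closed $g_0$-orbit in $c$, of a fixed continuous function, the infinitesimal stretch of \cite{GKL22}. Every periodic measure is a weak limit of non-periodic invariant measures, hence by \cite{Sig72} of measures on primitive orbits whose lengths tend to infinity (compare \cite[Appendix A]{GKL22}). So $\mc{L}_-(g)\leq L_g/L_{g_0}-1\leq\mc{L}_+(g)$, and $d_L(g,g_0)\leq2(|\mc{L}_+(g)|+|\mc{L}_-(g)|)$.
\end{proof}

\end{document}
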